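\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tow}{\operatorname{tow}}
\newcommand{\corr}{\operatorname{corr}}

\begin{document}

\title{On the cost of removing and testing $K_4$\\ and other four-chromatic graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The graph removal lemma is the basic case of the theorem that hereditary properties are testable. Fox showed that its constant $1/\delta$ is at most a tower of twos of height $O(\log(1/\eps))$, whereas the classical lower bound is only quasi-polynomial in $1/\eps$.

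We show that Fox's bound is sharp, up to the constant in the height, for the complete graph $K_4$. The same holds for every graph of chromatic number at least four, and for every graph whose core has a $3$-connected subgraph. For each such graph $H$, testing $H$-freeness needs a tower-type number of queries, even adaptively and with two-sided error. These results come from a universality theorem: every relation among four $N$-bit labels can be enforced by constraints on pairs, after adding auxiliary labels, at a cost in density of only $2^{O(\log^* N)}$. The case of the triangle remains open.
\end{abstract}

\tableofcontents

\section{Introduction}

The qualitative theory of testing hereditary properties of dense graphs is essentially complete, but the constants that it supplies are enormous. This paper shows that they have to be, already for the property of containing no $K_4$. We determine the order of the tower height in the removal lemma for every graph that is not $3$-colourable.

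\subsection{Previous results}

Let $H$ be a graph with $v(H)$ vertices and $e(H)$ edges. A graph on $n$ vertices is \emph{$\eps$-far} from being $H$-free if more than $\eps n^2$ of its edges must be deleted to destroy all copies of $H$. Let $\delta_H(\eps)$ be the supremum of those $\delta$ for which every such graph has more than $\delta n^{v(H)}$ copies of $H$. The \emph{graph removal lemma} of Ruzsa and Szemer\'edi \cite{RS} and Erd\H{o}s, Frankl and R\"odl \cite{EFR} states that $\delta_H(\eps)>0$. It follows that $H$-freeness is testable with one-sided error.

Alon and Shapira \cite{AS-her} extended this conclusion to all hereditary graph properties, and R\"odl and Schacht \cite{RoSc} to hypergraphs. Austin and Tao \cite{AT} treated directed and coloured hypergraphs, and showed that monotone properties can also be repaired by local rules. The arguments in \cite{AT} use compactness and give no bounds. When infinitely many graphs are forbidden, no general bound is possible \cite{AS-mon}. For a single forbidden graph the best upper bound is the following, where $\tow(x)$ denotes a tower of $\lfloor x\rfloor$ twos. A second proof appears in \cite{MS}.

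\begin{theorem}[Fox \cite{Fox}]\label{fox}
For every graph $H$ we have $1/\delta_H(\eps)\le \tow(O_H(\log(1/\eps)))$ as $\eps\to0$.
\end{theorem}

In the other direction, Behrend's construction \cite{Beh} gives $1/\delta_H(\eps)\ge (1/\eps)^{c\log(1/\eps)}$ for the triangle \cite{RS}, and Alon \cite{Alon} extended this to all non-bipartite $H$. To our knowledge, no lower bound beyond quasi-polynomial has been published for any fixed $H$. Whether a tower is needed is listed as a major open problem in the survey \cite{GS}; see also \cite{CF-survey}. The tower-type lower bounds of Gowers \cite{Gow} and of Conlon and Fox \cite{CF} concern regularity lemmas, and so restrict only certain methods of proof. The lower bound of Fox and Zhao \cite{FZ} concerns the size of an approximate homomorphic image, which is a different quantity.

\subsection{General setup}

Our constructions take place on a fixed small graph $F$ with vertex set $V$. The reader may take $F=K_4$ throughout.

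\begin{definition}[Admissible graphs]
A graph $F$ is \emph{admissible} if it has minimum degree at least three and, for every edge $ij$, the graph $F-\{i,j\}$ is connected and each of its edges lies on a cycle of $F$ that misses at least one of $i,j$.
\end{definition}

\begin{definition}[Relations and reductions]\label{red}
A \emph{relation} is a subset $R$ of a product $\prod_{i\in V}X_i$ of finite non-empty sets. We call $x_i$ the \emph{label} of the vertex $i$. Let $R'\subset\prod_{i\in V}(X_i\times Y_i)$ be a second relation. Suppose that each edge $ij$ of $F$ carries a \emph{test}, that is, a condition on $(x_i,y_i,x_j,y_j)$. Say that $y$ is \emph{accepted} for $x$ if $(x,y)\in R'$ and all the tests pass. The tests \emph{reduce $R$ to $R'$ with efficiency $p$} if the following hold.
\begin{itemize}
\item (Soundness) If $x\notin R$, then no $y$ is accepted for $x$.
\item (Completeness) If $x\in R$, then there is a non-negative measure $\pi_x$ of total mass at least $p$ on the accepted $y$ whose marginal on $Y_i\times Y_j$ is, for every edge $ij$, pointwise at most the uniform probability measure.
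\end{itemize}
If $R'$ is the whole product, we say that $R$ is \emph{verified} with efficiency $p$.
\end{definition}

Thus a verification enforces $R$ by constraints on pairs, while keeping the solutions well spread over every edge.

\subsection{New results}

Recall that the \emph{core} of $H$ is a smallest subgraph $H_0$ to which $H$ has a homomorphism. Every homomorphism from $H_0$ to itself is an automorphism.

\begin{theorem}[Fox's bound is sharp]\label{main}
Let $H$ be a graph of chromatic number at least four, or a graph whose core has a $3$-connected subgraph. There are constants $c,C>0$ such that, for all small $\eps>0$,
$$\tow(c\log(1/\eps))\le 1/\delta_H(\eps)\le \tow(C\log(1/\eps)).$$
\end{theorem}

The theorem covers every clique on at least four vertices. It also covers some $3$-chromatic graphs, such as the Petersen graph.

\begin{corollary}[Testing needs a tower of queries]\label{testing}
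Let $H$ be as in Theorem \ref{main}. Any algorithm that distinguishes, with probability $2/3$, large $H$-free graphs from those that are $\eps$-far from $H$-free must make at least $\tow(\Omega_H(\log(1/\eps)))$ adjacency queries. This includes adaptive algorithms with two-sided error.
\end{corollary}

By Theorem \ref{fox} this too is sharp up to the constant in the height. In particular, every effective version of the testability theorems of \cite{AS-her,RoSc,AT} has at least tower-type bounds, even for a monotone graph property that is defined on four vertices.

Both results will be deduced from the next one. Here $\log^* N$ is the number of iterated logarithms needed to bring $N$ down to at most $1$.

\begin{theorem}[Every relation can be verified cheaply]\label{verify}
Let $F$ be admissible, and let $R\subset\prod_{i\in V}X_i$ be any relation with $|X_i|\le 2^N$ for all $i$. Then $R$ can be verified with efficiency $2^{-O_F(1+\log^* N)}$.
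\end{theorem}

\begin{remark}
The proof makes essential use of three edges at each vertex. It gives no new bound for the triangle, for other odd cycles, or for the $(6,3)$-problem of \cite{RS}.
\end{remark}

\subsection{Outline of the method}

We measure a relation by the size $S$ of a circuit that recognises it, and reduce $S$ to $\exp((\log\log S)^{O(1)})$ at constant cost. This takes $O(\log S)$ rounds, each of which halves the size of the circuit and is almost free. A round turns the circuit into linear equations modulo a large number $q$, turns these into arithmetic progressions along cycles of $F$, and turns the progressions back into a circuit.

The saving occurs in the last step. By convexity, a progression modulo $q$ can be certified from its carries, which take $O(1)$ bits rather than $\log q$ bits. To use this, the circuit must estimate sums over long tables that it cannot afford to read. Lemma \ref{sampling} shows that three edges at a vertex can certify that a small sample of such a table is representative. Each use of that lemma leaves one equality unchecked. All of these equalities are settled together at the end, and this is the only place where a constant factor is lost.

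Several ingredients come from earlier work. The convexity argument is Behrend's \cite{Beh}, in the graph form of \cite{RS}. Viewing such constructions as multiparty protocols goes back to Chandra, Furst and Lipton \cite{CFL}; see also \cite{LPS}. Additive sharing and multiplication on shares are standard in secure computation \cite{BGW}, as are the packing devices \cite{FY,CCXY} in Lemma \ref{corr}. Comparing two lists that differ in a hidden place is borrowed from private information retrieval \cite{CGKS}. Repeatedly shrinking a verifier is in the spirit of proof composition \cite{ArSa}.

\subsection{Summary of notation}

We write $[n]=\{1,\dots,n\}$, $\Z_q=\Z/q\Z$, and $f(W)=\sum_{a\in W}f(a)$. A \emph{$\rho$-random} subset contains each element independently with probability $\rho$. Distances between distributions are in total variation. The conjunction of two relations is written $R\wedge R'$, and a relation is identified with its pullback to larger label sets. Implied constants depend only on $F$ and $H$.

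We use the Gilbert--Varshamov bound in the following form. For each prime field $\F$ there is $c>0$ such that, whenever $n\ge d/c$, some linear map $\F^d\to\F^n$ sends every non-zero vector to a vector with at least $cn$ non-zero entries. We call such a map a \emph{good code}.

\section{Proofs of the lower bounds}

In this section we assume Theorem \ref{verify}.

\begin{lemma}\label{adm}
If $H$ is as in Theorem \ref{main}, then its core $H_0$ has an admissible induced subgraph $F$.
\end{lemma}

\begin{proof}
If $H_0$ has a $3$-connected subgraph, let $F$ be induced on the same vertices. Then $F-i$ is $2$-connected for each $i$, so $F$ is admissible.

Otherwise $H_0$ is not $3$-colourable. Let $F$ be a minimal induced subgraph that is not $3$-colourable. It has minimum degree at least three. If $ij$ is an edge and $F-\{i,j\}$ were disconnected, we could $3$-colour each component together with $i,j$ and match the colours on $ij$. So $F-\{i,j\}$ is connected. Also, $F$ has no cut with at most two edges: we could $3$-colour both sides and shift the colours on one side cyclically, and each cut edge excludes only one of the three shifts.

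Suppose that an edge $g$ of $F-\{i,j\}$ is a bridge of both $F-i$ and $F-j$. Then $g$ separates $F-\{i,j\}$ into two sides, and each of $i,j$ has neighbours in at most one side. Adding $i$ and $j$ to those sides gives a cut of $F$ contained in $\{g,ij\}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The upper bound is Theorem \ref{fox}. For the lower bound, take $F$ from Lemma \ref{adm} and apply Theorem \ref{verify} to the relation $\sum_{i\in V}x_i=0$ on $X_i=\F_2^N$. We obtain sets $W_i=X_i\times Y_i$, tests, and measures $\pi_x$, with efficiency $p=2^{-O(\log^*N)}$. Choose $x$ uniformly from the relation, and then $y$ according to $\pi_x$. Any two of the $x_i$ are independent and uniform. After normalising, we get a probability measure $\pi$ on the tuples in $\prod_i W_i$ that pass all the tests, and its marginal on each edge is at most $1/p$ times uniform. By soundness, at most a fraction $2^{-N}$ of all tuples pass all the tests.

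For vertices $i$ of $H_0$ outside $F$, let $W_i$ be a single point. Blow up each $W_i$ evenly to a set of size $n_0$, where $n_0$ is an arbitrarily large common multiple of the $|W_i|$. Define a graph $G$ on the union of these sets, with $n=v(H_0)n_0$ vertices. For an edge $ij$ of $F$, join the pairs that pass its test. For any other edge $ij$ of $H_0$, join all pairs.

The graph $G$ maps homomorphically to $H_0$. Hence every homomorphism $H_0\to G$ uses each part once, and the number of them is at most $\delta n^{v(H_0)}$, where $\delta=v(H_0)!\,2^{-N}$. As $H_0\subset H$, there are at most $\delta n^{v(H)}$ copies of $H$ in $G$.

Now delete at most $pn_0^2/(2e(H))$ edges from $G$. Fix a homomorphism $\psi\colon H\to H_0$, choose a tuple $w$ according to $\pi$, and send each vertex $u$ of $H$ to an independent random copy of $w_{\psi(u)}$. Each edge of $H$ lands on a deleted edge with probability at most $1/(2e(H))$. The map is injective with probability $1-O(1/n_0)$. So some copy of $H$ survives, and $G$ is $\Omega(p)$-far from $H$-free. Taking $N=\tow(c\log(1/\eps))$ with $c$ small completes the proof.
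\end{proof}

\begin{proof}[Proof of Corollary \ref{testing}]
We use a standard blow-up argument; compare \cite{AS-dir}. Let $G$ and $\delta$ be as above, and sample $s=\lfloor(100\delta)^{-1/v(H_0)}\rfloor$ vertices of $G$ independently. Form an $n$-vertex graph $G'$ by making each vertex an independent random copy of one of these. With probability at least $0.99$ the sample spans no homomorphic image of $H_0$, and then $G'$ is $H$-free.

An algorithm with $Q$ queries inspects at most $2Q$ vertices. In $G'$ these are within distance $O(Q^2/s)$ of independent samples from $G$. In a random relabelling of $G$ they are within $O(Q^2/n)$ of such samples. Since $n$ is arbitrarily large, $Q=\Omega(\sqrt s)$.
\end{proof}

\section{Proof of the verification theorem}

Fix an admissible graph $F$. Name one of its vertices $1$, and name three neighbours of that vertex $2,3,4$.

\subsection{Reduction to a compression step}

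\begin{lemma}[Rules for reductions]\label{rules}
\begin{itemize}
\item[(i)] Reductions can be composed, and their efficiencies multiply.
\item[(ii)] A reduction of $R$ to $R'$ also reduces $R\wedge P$ to $R'\wedge P$, with the same efficiency.
\item[(iii)] Suppose that for each $x\in R$ there is a random $y$ that is accepted with probability at least $1-\eta$, and whose restriction to each edge is within $\eta$ of uniform. Then completeness holds with $p=1-(e(F)+1)\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), use the measure $\pi_x(y)\pi'_{(x,y)}(y')$. Part (ii) is immediate. For (iii), let $\nu_e$ be the marginal on the edge $e$ and let $u_e$ be uniform. Restrict the law of $y$ to the accepted tuples and multiply it by $\prod_e\min(1,u_e/\nu_e)$. The marginal on $e$ is now at most $u_e$, and each factor removes mass at most $\eta$.
\end{proof}

\begin{definition}[Complexity]
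A relation has \emph{complexity at most $S$} if it can be decided as follows. Each vertex sends a binary \emph{message}, which is an arbitrary function of its label. A non-deterministic Boolean circuit with at most $S$ wires, counting inputs and witness bits, then accepts or rejects the messages.
\end{definition}

\begin{proposition}[Compression]\label{compress}
If $S_0$ is large, then every relation of complexity at most $S_0$ reduces, with efficiency $\Omega(1)$, to a relation of complexity $\exp(O((\log\log S_0)^7))$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{verify} assuming Proposition \ref{compress}]
The relation $R$ has complexity $2^{O(N)}$. Two applications of the proposition take any large $S_0$ below $\log S_0$. So after $O(1+\log^*N)$ applications we reach a relation of bounded complexity $S$.

To verify this relation, give each vertex a guess for the whole tuple of messages. Each edge tests that its two guesses agree, that they are correct about its two endpoints, and that the circuit accepts them. This is sound because $F$ is connected, and it has efficiency at least $2^{-2S}$.
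\end{proof}

\subsection{Reduction to three cheap steps}\label{three}

It remains to prove Proposition \ref{compress}. Fix a prime $b>\max(32,|V|)$, and let $S_0$ be large. Put
$$L=\lceil\log_2S_0\rceil,\qquad \ell=\lceil\log_2L\rceil,\qquad m=b^\ell .$$
Let $t$ be the power of two in $[\ell^7,2\ell^7)$, and put
$$q=b^t,\qquad K=2^{20\lceil\log_2q\rceil},\qquad M=K^4 .$$
Then $L\le m$ and $q^{20}\le K\le\exp(O(\ell^7))$. For each fixed $C$ we have $m^C\le q$ and $K^C\le S_0$.

To prove completeness we fix $x\in R$ and describe a random choice of $y$, the \emph{honest run}, in a bounded number of stages. The \emph{view} of an edge is the part of $y$ chosen so far at its endpoints. A stage is \emph{invisible} if, for every edge, the old view and the new labels are jointly within $O(1/q)$ of the old view together with independent uniform labels. By Lemma \ref{rules}(iii), an honest run that has invisible stages and is accepted with probability $1-O(1/q)$ gives efficiency $1-O(1/q)$.

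A \emph{private string} of an edge $e$, with values in a finite abelian group, is the sum of two new labels, one at each endpoint of $e$. To \emph{deal} a value to $e$, choose these two labels uniformly subject to their sum. Any other edge sees at most one of them, and that label is uniform and independent of everything else it sees. In the same way, \emph{sharing} a value additively among three vertices is invisible. A circuit can read a private string by receiving both summands as messages.

A \emph{flag} is a pair $\phi=(w,e)$, where $e$ is an edge containing the vertex $w$. For each flag, fix two further edges $e',e''$ containing $w$. For each flag we also give each of the vertices $1,2,3$ a label in $\Z_M$, and we call the sum $\omega_\phi$ of these three labels the \emph{secret column} of $\phi$. These labels are regarded as part of $x$ in Propositions \ref{p-circ}--\ref{p-prog}.

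\begin{definition}[Deferred comparisons]
A \emph{deferred comparison} at $\phi=(w,e)$ consists of a relation $P$ of complexity $O(K^9)$ and two functions $\mu,\mu'\colon\Z_M\to\Z\cap[0,K^{7/2}]$. The function $\mu$ is determined by the labels on $e$, and $\mu'$ by the labels on $e'$. We require that $P$ imply
$$\mu(\omega)=\mu'(\omega)\ \text{ for }\omega\ne\omega_\phi,\qquad \mu(\omega_\phi)\ge\mu'(\omega_\phi).$$
The comparison is \emph{tight} if $P$ holds and $\mu(\omega_\phi)=\mu'(\omega_\phi)$.

We write $R\rightsquigarrow R'$ if $R$ reduces with efficiency $1-O(1/q)$ to the conjunction of $R'$ with the assertion that $O(1)$ deferred comparisons are tight.
\end{definition}

We need two kinds of linear relation. In both, $z_i\in\Z_q^d$ is a function of the label of $i$. A \emph{zero-sum relation of length $d$} asserts that $\sum_{i\in V}z_i=0$. A \emph{progression relation of length $d$} concerns a cycle of $F$, with its vertices renumbered $1,\dots,k$ in cyclic order. It asserts that $z_{i+1}-z_i$ is the same for all $i\in[k-1]$.

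\begin{proposition}[From circuits to zero sums]\label{p-circ}
Let $R$ have complexity at most $S$, where $K^{20}\le S\le S_0$. Then $R\rightsquigarrow R_0\wedge R_1$, where $R_0$ is a zero-sum relation of length $d$ with $K^{15}\le d=O(S\ell^3/t)$, and $R_1$ has complexity $O(S\ell^5/m+K^9)$.
\end{proposition}

\begin{proposition}[From zero sums to progressions]\label{p-zero}
A zero-sum relation of length $d$ reduces with efficiency $1$ to a conjunction of $O(1)$ progression relations of length $d$.
\end{proposition}

\begin{proposition}[From progressions to circuits]\label{p-prog}
If $R$ is a progression relation of length $d$, where $K^{15}\le d\le S_0$, then $R\rightsquigarrow R'$ for some $R'$ of complexity $O(d\ell^3)$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{compress} assuming Propositions \ref{p-circ}--\ref{p-prog}]
Give the vertices $1,2,3$ their shares of the secret columns. Applying the three propositions in turn replaces complexity $S\ge K^{20}$ by
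$$O(S\ell^6/t+S\ell^5/m+K^9)\le S/2 .$$
After at most $L$ such rounds we reach a relation $R^*$ of complexity at most $K^{20}$, together with the assertion that $O(L)$ deferred comparisons are tight. For every value of the shares, the efficiency so far is at least $1-O(L/q)\ge1/2$.

For each flag $\phi$, let $\mu_\phi$ and $\mu'_\phi$ be the sums of the functions $\mu$ and $\mu'$ over the comparisons at $\phi$. Their values lie in $[0,M)$. If all the relations $P$ hold, then $\mu_\phi=\mu'_\phi$ away from $\omega_\phi$, and equality at $\omega_\phi$ makes every comparison at $\phi$ tight.

Give $e$ private strings $u,v$ and give $e'$ private strings $u',v'$, all of which are functions $\Z_M\to\{0,\dots,M-1\}$. Let $P_\phi$ be the relation
$$u=u'\text{ and }v=v'\text{ away from }\omega_\phi,\qquad u(\omega_\phi)=v'(\omega_\phi).$$
The edge $e$ tests that $u$ agrees with $\mu_\phi$ at exactly one point and that $v$ agrees with it nowhere. The edge $e'$ tests that $v'$ agrees with $\mu'_\phi$ at exactly one point and that $u'$ agrees with it nowhere. Our new relation is the conjunction of $R^*$, all the $P$, and all the $P_\phi$. It has complexity at most $K^{21}$.

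\emph{Soundness.} If $u$ agreed with $\mu_\phi$ at a point other than $\omega_\phi$, then $u'$ would agree with $\mu'_\phi$ there. So $u(\omega_\phi)=\mu_\phi(\omega_\phi)$, and similarly $v'(\omega_\phi)=\mu'_\phi(\omega_\phi)$. Hence all the comparisons are tight, and the original relation holds.

\emph{Completeness.} Choose the shares of the secret columns independently and uniformly. Choose the labels of the earlier rounds by the measure already constructed, so that $\mu_\phi=\mu'_\phi$. For each flag independently, choose $u,v,u',v'$ uniformly subject to $P_\phi$ and the tests.

Given all earlier choices, the pair $(u,v)$ has density at most $M(1-1/M)^{-2M}\le16M$ with respect to the uniform measure. This density vanishes unless $\omega_\phi$ is the unique point at which $u$ agrees with $\mu_\phi$, and that point is determined by the view of $e$. The same holds for $(v',u')$ and $e'$.

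Now fix an edge. For every value of the shares, the earlier labels on this edge have marginal at most uniform. Given the shares that the edge sees, the $\omega_\phi$ are independent and uniform, because the edge misses one of $1,2,3$. Averaging over them cancels each factor $M$. There are $2e(F)$ flags, so the whole view of the edge has density at most $16^{2e(F)}$. Dividing our measure by this constant gives efficiency $\Omega(1)$.
\end{proof}

\subsection{Certified sampling}

Appendix \ref{app} describes how a subset of density about $\rho$ in a set $I$ is \emph{stored at rate $\rho$}. It also gives a small circuit, the \emph{sampler}, that turns a uniform string into an almost $\rho$-random stored set. A \emph{private list of rate $\rho$} of an edge is the output of the sampler on a private string of that edge. To deal a set as a private list, deal a uniformly random preimage of it under the sampler. If the set is within $\eta$ of $\rho$-random, then a preimage exists with probability at least $1-\eta-S_0^{-2}$, and the string dealt is within $\eta+S_0^{-2}$ of uniform. A reduction deals only $O(M)$ lists, so the errors $S_0^{-2}$ are negligible.

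\begin{lemma}[Certified sampling]\label{sampling}
Let $\phi=(w,e)$ be a flag and let $\rho\in\{1,1/m\}$. Let $I$ be a set whose size is a power of two between $K^{10}$ and $S_0^2$. Let $f\colon I\to\Z\cap[-q^2,q^2]$ be determined by the label of $w$. Let $Z=I$ if $\rho=1$, and otherwise let $Z\subset I$ be a private list of $e$ of rate $\rho$.

One can add private lists and tests at $e,e',e''$, one deferred comparison, and a non-deterministic circuit with $O(\rho|I|\ell^3+K^9)$ wires that outputs a stored set $T_0\subset Z$ and an integer $s$, so that the following hold.
\begin{itemize}
\item[(i)] If the tests pass, the comparison is tight and the circuit accepts, then
$$|s-f(T_0)|\le q^{-4}|I|.$$
\item[(ii)] Suppose that in the honest run there is a random set $T\subset I$ with two properties. First, $Z$ is $\rho$-random given $T$ and $f$. Second, $Z\setminus T$ is $\rho$-random in $I\setminus T$ given $T$ and the present view of $e'$, and likewise for $e''$. Then the new lists can be dealt invisibly so that, with probability $1-O(1/q)$, the hypotheses of (i) hold with $T_0=Z\cap T$.
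\end{itemize}
\end{lemma}

\begin{proof}
Put $\rho_j=2^{-j}\rho$, and choose $J$ with $K\le\rho_J|I|<2K$. Then $1\le J\le2L$.

\emph{The lists.} Put $Z_0=Z$. For $1\le j<J$, give $e$ a private list $Z_j\subset I$ of rate $\rho_j$. For $0\le j<J$, give $e'$ and $e''$ private lists $Z'_j,Z''_j\subset I$ of rate $\rho_{j+1}$. For each of these lists $W$, including $Z_0$, its owner tests that
\begin{equation}\label{listtest}
|f(W)-\sigma f(I)|\le q^{-5}\sigma|I|,
\end{equation}
where $\sigma$ is the rate of $W$. All three edges contain $w$, so they can do this. The circuit guesses sets $T_0,\dots,T_J$ and $U'_j,U''_j$ for $0\le j<J$, and checks the disjoint decompositions
\begin{equation}\label{decomp}
Z_j=T_j\sqcup U'_j\sqcup U''_j,\qquad Z'_j=U'_j\sqcup T_{j+1},\qquad Z''_j=U''_j\sqcup T_{j+1}.
\end{equation}
By Lemma \ref{stored}, this takes $\sum_jO(\rho_j|I|\ell^2(\ell+j))=O(\rho|I|\ell^3)$ wires.

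\emph{The comparison.} Let $I^*=I\times A$, where $A\supset\Z\cap[-q^2,q^2]$ is an interval of integers whose size is a power of two and is $O(q^2)$. For each $\omega\in\Z_M$, give $e$ and $e'$ private lists $E_\omega$ and $E'_\omega$ in $I^*$ of rate $\rho^*=K^2\rho_J$. Each has $O(K^3q^2)$ elements. Let $P$ assert that $E_\omega=E'_\omega$ for $\omega\ne\omega_\phi$, and that $E'_{\omega_\phi}\subset E_{\omega_\phi}$. Let $\mu(\omega)$ be the number of $(a,v)\in E_\omega$ with $v\ne f(a)$, and define $\mu'(\omega)$ from $E'_\omega$ in the same way. This is a deferred comparison.

The circuit checks that $E_{\omega_\phi}\setminus E'_{\omega_\phi}$ has the form $\{(a,v_a):a\in T_J\}$, and outputs $s=2^J\sum_av_a$. This check and the relation $P$ each need $O(K^9)$ wires.

\emph{Proof of (i).} Tightness gives $v_a=f(a)$ for all $a\in T_J$, so $s=2^Jf(T_J)$. By \eqref{decomp},
$$f(T_j)-2f(T_{j+1})=f(Z_j)-f(Z'_j)-f(Z''_j).$$
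When we apply \eqref{listtest} on the right, the main terms cancel, since $\rho_j=2\rho_{j+1}$. So the left side is at most $2q^{-5}\rho_j|I|$ in absolute value. Multiplying by $2^j$ and summing over $j$ gives $|f(T_0)-s|\le2Jq^{-5}|I|\le q^{-4}|I|$.

\emph{Proof of (ii).} Put $T_0=Z\cap T$ and $U_0=Z\setminus T$. For $j\ge1$, choose fresh independent $\rho_j$-random subsets $T_j\subset T$ and $U_j\subset I\setminus T$. Split each $U_j$ into $U'_j$ and $U''_j$ by fair coins, and define the lists by \eqref{decomp}. Choose the $E'_\omega$ to be fresh independent $\rho^*$-random sets. Put $E_\omega=E'_\omega$ for $\omega\ne\omega_\phi$, and
$$E_{\omega_\phi}=E'_{\omega_\phi}\cup\{(a,f(a)):a\in T_J\}.$$
This union is disjoint except with probability at most $|I|\rho_J\rho^*=O(K^4/|I|)$.

Condition on $T$ and the old view of $e'$. The lists $Z'_j$ and $E'_\omega$ are then independent, and each is random of its own rate. The same holds for $e''$ and the lists $Z''_j$. For $e$, condition on everything chosen before this stage. Its new lists are independent, because $T_J$ occurs in none of $Z_0,\dots,Z_{J-1}$. All of them are random of their own rates except $E_{\omega_\phi}$, in which at most $|I|$ elements have their probability raised from $\rho^*$ to $\rho^*+\rho_J(1-\rho^*)$. The $\chi^2$-divergence of this list from a $\rho^*$-random set is at most
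$$(1+\rho_J^2/\rho^*)^{|I|}-1\le\exp(2/K)-1 .$$
So its distance from such a set is $O(K^{-1/2})$, and the stage is invisible.

Finally, each list in \eqref{listtest} is $\sigma$-random given $f$, and $\sigma|I|\ge K$. By Chebyshev's inequality it fails its test with probability at most $q^{14}/K\le q^{-6}$. There are $O(L)$ such tests.
\end{proof}

\subsection{Proof of Proposition \ref{p-prog}}

Let the cycle be $1,\dots,k$, and let the relation assert that $x_1,\dots,x_k\in\Z_q^d$ form a progression. Since $k<b$, a progression can take arbitrary prescribed values at any two positions, and is determined by them.

Take a good code $\F_b^d\to\F_b^{n/2}$, where $n=\Theta(d)$ is a power of two, and lift its matrix to a matrix $G$ over $\Z_q$. Every non-zero $x\in\Z_q^d$ is $b^r$ times a vector that is non-zero modulo $b$, for some $r<t$. Hence $Gx$ has $\Omega(n)$ non-zero entries.

Give each vertex $i$ of the cycle a label $y_i\in\Z_q^{n/2}$. In the honest run $y_1,\dots,y_k$ is a uniformly random progression, which is invisible. Regard
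$$z_i=(y_i,\;y_i+Gx_i)$$
as a vector in $\{0,\dots,q-1\}^n$, and write $z(a)=(z_1(a),\dots,z_k(a))$. It suffices to enforce that $z(a)$ is a progression modulo $q$ for all but $O(n/\sqrt q)$ values of $a$. Indeed, each $G(x_{i-1}-2x_i+x_{i+1})$ then has $O(n/\sqrt q)$ non-zero entries, so that $x_{i-1}-2x_i+x_{i+1}=0$.

For $z\in\Z^k$ put
$$Q(z)=(k-1)\sum_{i<k}(z_{i+1}-z_i)^2-(z_k-z_1)^2 .$$
By the Cauchy--Schwarz inequality, $Q(z)$ is a non-negative integer that vanishes exactly on progressions. Let $\Gamma=\{0,\dots,2^k-1\}^k$. If $z(a)$ is a progression modulo $q$, then $Q(z(a)+qc)=0$ for some vector of carries $c\in\Gamma$. Otherwise $Q(z(a)+qc)\ge1$ for every $c$. There are integer linear forms $\lambda_i$, with bounded coefficients, such that
\begin{equation}\label{expand}
Q(z+qc)=Q(z)+q\sum_{i=1}^kz_i\lambda_i(c)+q^2Q(c).
\end{equation}

We estimate the sum over $a$ of each term in \eqref{expand}. For the first, each edge $ij$ of the cycle tests that $\sum_a(z_i(a)-z_j(a))^2$ is within $n/q$ of $n\tau$, where $\tau=(q^2-1)/6$. In the honest run the pairs $(z_i(a),z_j(a))$ are independent and uniform within each half of $[n]$. So by Chebyshev's inequality the test fails with probability $O(q^6/n)$.

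For the second term, apply Lemma \ref{sampling} at one flag of each vertex $i$ of the cycle, with
$$\rho=1,\qquad I=[n]\times\Gamma,\qquad f_i(a,c)=z_i(a)\lambda_i(c).$$
Call the resulting integers $s_i$. The relation $R'$ asserts that these $k$ circuits accept with a common output $T_0$ of the form $\{(a,c_a):a\in[n]\}$, and that the quantity
$$\Theta=((k-1)^2-1)n\tau+q\sum_is_i+q^2\sum_aQ(c_a)$$
is at most $n/\sqrt q$. Its complexity is $O(n\ell^3+K^9)=O(d\ell^3)$.

If the tests pass and the comparisons are tight, then \eqref{expand} and Lemma \ref{sampling}(i) give
\begin{equation}\label{theta}
\sum_aQ(z(a)+qc_a)=\Theta+O(n/q).
\end{equation}
So $R'$ implies that all but $O(n/\sqrt q)$ of the $z(a)$ are progressions modulo $q$, which proves soundness. In the honest run, choose the $c_a$ to make the left side of \eqref{theta} vanish, and take $T=\{(a,c_a):a\in[n]\}$. The hypotheses of Lemma \ref{sampling}(ii) are automatic when $\rho=1$, and \eqref{theta} gives $\Theta=O(n/q)$. This proves completeness. \qed

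\subsection{Proof of Proposition \ref{p-zero}}

Let the relation be $\sum_ix_i=0$, with $x_i\in\Z_q^d$. For each cycle of $F$, fix a numbering of its vertices in cyclic order. Let $\gamma$ range over all choices of a cycle together with three of its vertices. If these three have positions $h<h'<h''$, then every progression $y$ on the cycle satisfies
$$(h''-h')y_h-(h''-h)y_{h'}+(h'-h)y_{h''}=0 .$$
Write this identity as $\sum_i\lambda_i^\gamma y_i=0$. The coefficient $\lambda^\gamma_i$ is a unit of $\Z_q$ at the three chosen vertices, and is zero elsewhere.

Each vertex $i$ holds a tuple $(y_i^\gamma)$ of elements of $\Z_q^d$, with one entry for each $\gamma$ whose cycle contains $i$, subject to
\begin{equation}\label{split}
\sum_\gamma\lambda_i^\gamma y_i^\gamma=x_i .
\end{equation}
By admissibility, $i$ lies on a cycle, so some coefficient in \eqref{split} is a unit. We solve for that entry and take the other entries as the new label of $i$. There are no tests. The new relation asserts that $y^\gamma$ is a progression for every $\gamma$. Summing \eqref{split} over $i$ proves soundness.

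For completeness, choose the progressions uniformly subject to \eqref{split} at all vertices. We must show that this is possible, and that the labels on each edge $ij$ are uniform. Consider the homomorphism that sends a family of progressions to its tuples at $i$ and $j$, together with the left sides of \eqref{split} at the other vertices. Its image lies in the subgroup on which the left sides at all vertices sum to zero. The fibres of a homomorphism have equal size, so it suffices to show that the image is this whole subgroup.

The tuples at $i$ and $j$ can be prescribed arbitrarily, since a progression can take any values at two positions. Now let $uv$ be an edge of $F-\{i,j\}$, and let $g\in\Z_q^d$. Take a cycle through $uv$ that contains at most one of $i,j$. Let $w$ be that one, or any third vertex of the cycle if it contains neither. Let $\gamma$ consist of this cycle and the vertices $u,v,w$. Add to $y^\gamma$ the progression that vanishes at $w$ and equals $g/\lambda^\gamma_u$ at $u$. This changes the left side of \eqref{split} by $g$ at $u$ and by $-g$ at $v$. It changes neither the other left sides nor the tuples at $i$ and $j$. As $F-\{i,j\}$ is connected, these moves generate every change with sum zero. \qed

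\subsection{Proof of Proposition \ref{p-circ}}

We work in four stages. Each imposes some equations over $\Z_q$ whose terms are functions of single labels, and $R_0$ is the concatenation of all these equations. We identify $\Z_q^d$ with the set of strings of $td$ digits in base $b$.

\emph{Stage 1: moving the input to three vertices.} Write the bits of all the messages in separate digits of a vector in $\Z_q^{\lceil S/t\rceil}$. This vector is a sum of functions of single labels. Give the vertices $1,2,3$ labels $s_1,s_2,s_3$, with the equation that they sum to this vector. In the honest run they are a random sharing. Subject to the equation, $R$ is decided by a non-deterministic circuit $\mathcal C$ with $O(S)$ wires and input $(s_1,s_2,s_3)$.

\emph{Stage 2: passing to a correlation.} Apply Lemma \ref{corr} to $\mathcal C$. It gives a power of two $n=\Theta(S\ell^2)$, further labels $u_1,u_2,u_3$, and vectors $r_i=r_i(s_i,u_i)\in\{\pm1\}^n$. In the honest run the $u_i$ are a random sharing, and
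$$\corr:=\sum_{a\in[n]}r_1(a)r_2(a)r_3(a)$$
equals $n/2$. For soundness it suffices to enforce $\corr>n/2-n/L^2$.

\emph{Stage 3: splitting the correlation among three edges.} Give vertex $2$ a label $\alpha$ and vertex $3$ a label $\beta$, both in $\{0,\dots,m-1\}^n$. In the honest run they are uniform and independent. Let $\alpha^+$ and $\beta^+$ be the reductions of $\alpha+r_2$ and $\beta+r_3$ modulo $m$. Then
$$\alpha^+-\alpha=r_2+m\kappa_2,\qquad\beta^+-\beta=r_3+m\kappa_3,$$
where $\kappa_v\in\{0,\pm1\}^n$ is determined by the label of $v$. Let $\Lambda_v$ be the support of $\kappa_v$. Given $r_1,r_2,r_3$, the sets $\Lambda_2,\Lambda_3$ are independent $(1/m)$-random subsets of $[n]$.

Since $m=b^\ell$ and $t$ divides $n$, we may regard $\alpha,\alpha^+,\beta,\beta^+$ as elements of $\Z_q^{n\ell/t}$. Give the edges $12$, $13$ and $14$ private strings, with equations forcing them to equal $\beta^+$, $\alpha^+$ and $(\alpha,\beta)$ respectively. This is invisible, since $12$ learns only $(\alpha,\beta^+)$, $13$ learns only $(\alpha^+,\beta)$, and $14$ learns only $(\alpha,\beta)$.

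Let a bar denote subtraction of $(m-1)/2$. In each coordinate we have
$$r_1(\alpha^+-\alpha)(\beta^+-\beta)=r_1(\alpha^+-\alpha)\bar\beta^+\;-\;r_1\bar\alpha^+\bar\beta\;+\;r_1\bar\alpha\bar\beta .$$
The three terms on the right are known to $12$, $13$ and $14$ respectively. Each of these edges tests that its term, summed over $[n]$, is at most $n/q$ in absolute value. In the honest run, given the $r_i$, the summands are independent, have mean zero, and are bounded by $m^2$. So a test fails with probability at most $m^4q^2/n$. When the equations hold and the tests pass,
\begin{equation}\label{delta}
|\corr+\Delta|\le 3n/q,
\end{equation}
where
$$\Delta=\sum_{a\in\Lambda_2\cup\Lambda_3}r_1(a)\Big((r_2+m\kappa_2)(r_3+m\kappa_3)-r_2r_3\Big)(a).$$

\emph{Stage 4: reading the exceptional coordinates.} It remains to let a small circuit learn $r_1,r_2,r_3$ on most of $\Lambda_2\cup\Lambda_3$. We do the following for $v=2$ and then for $v=3$. By admissibility there is an edge $e_v=w_1w_2$ that contains neither $1$ nor $v$.

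Consider the vector in $\Z_q^{n/t}$ whose $a^{\rm th}$ digit is $\sum_{i=1}^32^i(1-r_i(a))$. This digit belongs to $\{0,4,\dots,28\}$, and the vector is a sum of functions of single labels. Give $v,w_1,w_2$ labels $\sigma_0,\sigma_1,\sigma_2$, with the equation that they sum to this vector. In the honest run they are a random sharing. In adding three numbers, the carry into any digit is $0$, $1$ or $2$. Since $b>32$, the three digits $\sigma_0(a),\sigma_1(a),\sigma_2(a)$ therefore determine $r_1(a),r_2(a),r_3(a)$.

Let $\Gamma$ be a set of pairs containing $\{0,\dots,b-1\}^2$, whose size is a bounded power of two. Put $I=[n]\times\Gamma$, and give $e_v$ a private list $Z\subset I$ of rate $1/m$. For $h=1,2$, apply Lemma \ref{sampling} to $Z$ at the flag $(w_h,e_v)$, with
$$f_h(a,c_1,c_2)=\begin{cases}1&\text{if }c_h\ne\sigma_h(a),\\0&\text{otherwise.}\end{cases}$$
The vertex $v$ sends the set $\Lambda_v$, stored at rate $1/m$, with $\kappa_v(a)$ and $\sigma_0(a)$ attached to each element $a$. If the set does not fit, the circuit rejects. The circuit checks that both sampling circuits accept, with outputs $s\le q^{-4}|I|$ and with a common set $T_0$. It checks that $T_0$ has exactly one element above each $a\in\Lambda_v$, and no others. It takes that element as a claim for the value of $(\sigma_1(a),\sigma_2(a))$.

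Having done this for both $v$, the circuit computes from the claimed digits a value $\Delta'$ for $\Delta$, resolving invalid or conflicting claims arbitrarily. It accepts if
\begin{equation}\label{final}
|\Delta'+n/2|\le3n/q .
\end{equation}
This defines $R_1$. By Lemmas \ref{sampling} and \ref{stored}, its complexity is $O(n\ell^3/m+K^9)=O(S\ell^5/m+K^9)$. The equations have total length $\Theta(n\ell/t)=\Theta(S\ell^3/t)$, which is at least $K^{15}$.

\emph{Soundness.} By Lemma \ref{sampling}(i), we have $f_h(T_0)\le2q^{-4}|I|$ in each of the four applications. So only $O(n/q^4)$ of the claims are wrong, and $|\Delta-\Delta'|=O(m^2n/q^4)\le n/q$. Then \eqref{delta} and \eqref{final} give
$$\corr\ge n/2-7n/q>n/2-n/L^2 .$$

\emph{Completeness.} In Stage 4, let $T=\{(a,\sigma_1(a),\sigma_2(a)):a\in[n]\}$. Let $Z\cap T$ be the part of $T$ above $\Lambda_v$, and let $Z\setminus T$ be a fresh $(1/m)$-random subset of $I\setminus T$.

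The edge $e_v$ contains neither $1$ nor $v$. So its earlier view and the set $T$ are jointly independent of the mask held by $v$, even given the $r_i$. This is still true for $v=3$, because Stage 4 for $v=2$ makes no use of $\beta$. Hence $Z$ is $(1/m)$-random given $T$ and that view, and dealing it is invisible.

The two auxiliary edges at $w_1$ and the two at $w_2$ are four distinct edges, all different from $e_v$. So none of them has any information on $Z\setminus T$ when its lists are dealt, and Lemma \ref{sampling}(ii) applies at both flags. With probability $1-O(1/q)$, the sets $\Lambda_v$ fit, all the tests pass, and $T_0=Z\cap T$ in each application. In that case $f_h(T_0)=0$, so the checks on $s$ succeed and $\Delta'=\Delta$. Since $\corr=n/2$, condition \eqref{final} follows from \eqref{delta}. \qed

\medskip
Together with the two standard constructions in the appendix, this completes the proof of Proposition \ref{compress}, and hence of all the results stated in the introduction.

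\appendix

\section{Some circuits and codes}\label{app}

We keep the parameters of Section \ref{three}, and put $D=L^4$.

Let $I$ be an ordered set whose size is a power of two and is at most $S_0^3$. Let $0<\rho\le1$ satisfy $\rho|I|\ge K$. Cut $I$ into intervals, called \emph{blocks}, of length $2^r$, where $D\le\rho2^r<2D$. A subset of $I$ is \emph{stored at rate $\rho$} by giving $8D$ slots to each block. Each slot is either blank or holds the $r$-bit position of an element in that block. Product sets are ordered lexicographically.

\begin{lemma}[Stored sets]\label{stored}
Each of the following can be done by a circuit with $O(\rho|I|\ell^2(\ell+\log(1/\rho)))$ wires.
\begin{itemize}
\item[(i)] Check equalities, inclusions and disjoint decompositions among $O(1)$ stored sets whose rates are within a constant factor of $\rho$. Match their elements by position, or by the first coordinate in a product $[n]\times\Gamma$ with $|\Gamma|=O(1)$, carrying along $O(1)$ attached bits.
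\item[(ii)] For $\rho\le1/2$, turn a uniform string into a stored set that is within $S_0^{-2}$ of $\rho$-random.
\end{itemize}
\end{lemma}

\begin{proof}
There are $O(\rho|I|/D)$ blocks, and $r=O(\ell+\log(1/\rho))$. So it suffices to use $O(D\ell^2r)$ wires for each block.

For (i), merge a bounded number of blocks so that the block boundaries agree. Then sort the $O(D)$ slots and compare neighbours. Batcher's network \cite{Bat} sorts them with $O(D\log^2D)=O(D\ell^2)$ comparators.

For (ii), throw a Poisson number of independent uniform points into the block, with mean $-2^r\ln(1-\rho)\in[D,4D)$. The set of occupied positions is exactly $\rho$-random. The number of points is within $D^{3/4}$ of its mean except with probability $\exp(-\Omega(L^2))$. We can therefore generate this number, with error $O(D2^{-10L})$, by comparing a uniform $10L$-bit integer with $O(D^{3/4})$ fixed thresholds. This takes $O(D^{3/4}L)=O(D)$ wires. Fill that many slots with uniform positions, and remove repetitions by sorting. Summing the errors over all blocks gives the claim.
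\end{proof}

\begin{lemma}[Circuits as correlations]\label{corr}
Let $K^{20}\le S\le S_0$. Let $\mathcal C$ be a non-deterministic circuit with $O(S)$ wires and input $(s_1,s_2,s_3)$. There are a finite vector space $\mathcal U$ over $\F_2$, a power of two $n=\Theta(S\ell^2)$, and maps $(s_i,u_i)\mapsto r_i\in\{\pm1\}^n$, where $u_i\in\mathcal U$, such that $\corr=\sum_ar_1(a)r_2(a)r_3(a)$ has the following properties.
\begin{itemize}
\item[(i)] If $\mathcal C$ accepts, then there is $u\in\mathcal U$ such that $\corr=n/2$ whenever $u_1+u_2+u_3=u$.
\item[(ii)] If $\mathcal C$ rejects, then $\corr\le n/2-n/L^2$ for all $u_1,u_2,u_3$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $\mathcal C$ consists of $gL=\Theta(S)$ NAND gates. Write $\circ$ for the coordinatewise product. We first construct linear maps $A,B\colon\F_2^{gL}\to\F_2^{n_0}$, with $n_0=O(S\ell^2)$, and a linear map $\Pi$ on the span $\mathcal W$ of the vectors $Ax\circ By$, such that
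\begin{equation}\label{mult}
\Pi(Ax\circ By)=x\circ y,\qquad \Pi w\ne0\ \Longrightarrow\ w\text{ has at least }2g\text{ non-zero entries}.
\end{equation}

Let $\mathbf k$ be the field of order $2^{\ell+2}\ge4L$, and let $\mathbf K$ be its extension of degree $2L$. Represent elements of $\mathbf K$ by polynomials over $\mathbf k$ of degree less than $2L$. A product in $\mathbf K$ is an $\F_2$-linear function of $O(L\ell^2)$ products of pairs of bits, each bit being linear in one factor. To see this, evaluate the two polynomials at $4L$ points of $\mathbf k$ and multiply the values bit by bit.

Split $x$ into $g$ groups of $L$ bits. Interpolate each group by a polynomial over $\mathbf k$ of degree less than $L$, and view this as an element of $\mathbf K$. The product of two such elements involves no reduction, so it determines the $L$ products of bits linearly. Next, interpolate the $g$ resulting elements by a polynomial $p_x$ over $\mathbf K$ of degree less than $g$. Fix $4g$ points $\xi\in\mathbf K$. Let $Ax\circ By$ list, in $4g$ groups, the bit products that compute the values $p_x(\xi)p_y(\xi)$.

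For any $w\in\mathcal W$, these $4g$ groups determine linearly the values of a polynomial of degree less than $2g$. This polynomial in turn determines $\Pi w$ linearly. If $\Pi w\ne0$, then the polynomial is non-zero, so at least $2g$ of the groups are non-zero. This proves \eqref{mult}.

Let $\mathcal U$ consist of the pairs $u=(z,w)$, where $z$ assigns a bit to each wire and $w\in\mathcal W$. Put $u=u_1+u_2+u_3$, and let $x$ and $y$ list the values that $z$ gives to the two inputs of each gate. Impose two systems of equations. The first is $w=Ax\circ By$. The second says that $\Pi w$ is the complement of the vector of gate outputs, that the input wires carry $(s_1,s_2,s_3)$, and that the output wire carries $1$. The second system has the form $v_1+v_2+v_3=0$, where $v_i\in\F_2^{O(S)}$ is a function of $(s_i,u_i)$. Replace it by its image under a good code of length $\Theta(S)$.

If $\mathcal C$ accepts, then some $u$ satisfies both systems. Suppose that $\mathcal C$ rejects. If the second system fails, then $\Omega(S)$ of its encoded equations fail. If it holds, then $\Pi w\ne x\circ y$, and so by \eqref{mult} at least $2g$ equations of the first system fail. In either case $\Omega(S/L)$ equations fail.

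Every equation has the form $\xi\eta+\zeta=0$, where each of $\xi,\eta,\zeta$ is a sum of three bits, the $i^{\rm th}$ of which is a function of $(s_i,u_i)$. Add trivial equations until there are $n/4$ in all, where $n=\Theta(S\ell^2)$ is a power of two. We have
$$2(-1)^{\xi\eta+\zeta}=(-1)^\zeta+(-1)^{\xi+\zeta}+(-1)^{\eta+\zeta}-(-1)^{\xi+\eta+\zeta},$$
and each of the four terms on the right is a product $r_1(a)r_2(a)r_3(a)$ of the required kind. With this choice, $\corr$ equals $n/2$ minus four times the number of failed equations. Since $n/L^2=o(S/L)$, both claims follow.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alon} N. Alon, \emph{Testing subgraphs in large graphs}, Random Structures Algorithms 21 (2002).

\bibitem{AS-dir} N. Alon and A. Shapira, \emph{Testing subgraphs in directed graphs}, J. Comput. System Sci. 69 (2004).

\bibitem{AS-her} N. Alon and A. Shapira, \emph{A characterization of the (natural) graph properties testable with one-sided error}, SIAM J. Comput. 37 (2008).

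\bibitem{AS-mon} N. Alon and A. Shapira, \emph{Every monotone graph property is testable}, SIAM J. Comput. 38 (2008).

\bibitem{ArSa} S. Arora and S. Safra, \emph{Probabilistic checking of proofs: a new characterization of NP}, J. ACM 45 (1998).

\bibitem{AT} T. Austin and T. Tao, \emph{On the testability and repair of hereditary hypergraph properties}, Random Structures Algorithms 36 (2010); arXiv:0801.2179.

\bibitem{Bat} K. E. Batcher, \emph{Sorting networks and their applications}, AFIPS Spring Joint Computer Conference, 1968.

\bibitem{Beh} F. A. Behrend, \emph{On sets of integers which contain no three terms in arithmetical progression}, Proc. Nat. Acad. Sci. USA 32 (1946).

\bibitem{BGW} M. Ben-Or, S. Goldwasser and A. Wigderson, \emph{Completeness theorems for non-cryptographic fault-tolerant distributed computation}, STOC 1988.

\bibitem{CCXY} I. Cascudo, R. Cramer, C. Xing and C. Yuan, \emph{Amortized complexity of information-theoretically secure MPC revisited}, CRYPTO 2018.

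\bibitem{CFL} A. Chandra, M. Furst and R. Lipton, \emph{Multi-party protocols}, STOC 1983.

\bibitem{CGKS} B. Chor, O. Goldreich, E. Kushilevitz and M. Sudan, \emph{Private information retrieval}, J. ACM 45 (1998).

\bibitem{CF} D. Conlon and J. Fox, \emph{Bounds for graph regularity and removal lemmas}, Geom. Funct. Anal. 22 (2012); arXiv:1107.4829.

\bibitem{CF-survey} D. Conlon and J. Fox, \emph{Graph removal lemmas}, Surveys in Combinatorics 2013; arXiv:1211.3487.

\bibitem{EFR} P. Erd\H{o}s, P. Frankl and V. R\"odl, \emph{The asymptotic number of graphs not containing a fixed subgraph and a problem for hypergraphs having no exponent}, Graphs Combin. 2 (1986).

\bibitem{Fox} J. Fox, \emph{A new proof of the graph removal lemma}, Ann. of Math. 174 (2011); arXiv:1006.1300.

\bibitem{FZ} J. Fox and Y. Zhao, \emph{Removal lemmas and approximate homomorphisms}, Combin. Probab. Comput. 31 (2022); arXiv:2104.11626.

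\bibitem{FY} M. Franklin and M. Yung, \emph{Communication complexity of secure computation}, STOC 1992.

\bibitem{GS} L. Gishboliner and A. Shapira, \emph{Polynomial property testing}, arXiv:2508.16878.

\bibitem{Gow} W. T. Gowers, \emph{Lower bounds of tower type for Szemer\'edi's uniformity lemma}, Geom. Funct. Anal. 7 (1997).

\bibitem{LPS} N. Linial, T. Pitassi and A. Shraibman, \emph{On the communication complexity of high-dimensional permutations}, ITCS 2019.

\bibitem{MS} G. Moshkovitz and A. Shapira, \emph{A sparse regular approximation lemma}, Trans. Amer. Math. Soc. 371 (2019).

\bibitem{RoSc} V. R\"odl and M. Schacht, \emph{Generalizations of the removal lemma}, Combinatorica 29 (2009).

\bibitem{RS} I. Z. Ruzsa and E. Szemer\'edi, \emph{Triple systems with no six points carrying three triangles}, Combinatorics (Keszthely, 1976), Colloq. Math. Soc. J\'anos Bolyai 18, 1978.

\end{thebibliography}

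\end{document}
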